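\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\concept}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\interior}{\operatorname{int}}
\theoremstyle{definition}
\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Co}{Corollary}
\newtheorem{Def}{Definition}

\title[Converses to obstructions to stabilization]{Converses to the topological obstructions to feedback stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classical obstructions to stabilizing a nonlinear control system by time-invariant feedback come from the Brouwer degree. We prove two converse theorems for dynamic feedback.

For a control-affine system with bracket-generating control vector fields and arbitrary drift, the degree is the only obstruction: if some feedback creates an isolated zero of index $\pm1$, then some feedback that is smooth away from the origin is globally stabilizing. For analytic systems of this kind, Coron's index condition is thus necessary and sufficient.

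For feedback that is also continuous at the origin, we give a necessary and sufficient condition for analytic, continuously null controllable systems whose nonzero equilibria are linearly controllable: some equilibrium must be deformable, through small closed trajectories, to one that meets the origin. As an application, we stabilize the system that Coron proposed as a possible counterexample to the sufficiency of his condition.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Brockett found that a controllable system
\begin{equation}\label{eq:sys}
\dot x=f(x,u),\qquad x\in\R^n,\quad u\in\R^m,\quad f(0,0)=0,
\end{equation}
need not admit a time-invariant feedback making the origin asymptotically stable \cite{brockett}. His obstruction and Coron's sharper \emph{index condition} \cite{coron90,coron07} both follow from the fact that an asymptotically stable zero of a vector field on $\R^n$ has index $(-1)^n$ \cite[\S52]{kz}. These obstructions largely disappear if the feedback may depend on time \cite{coron92,coron95}, but they survive if the controller is only given state variables of its own. They have been extended to compact sets \cite{kk,k23}, refined cohomologically \cite{cj}, and made parametric in Kvalheim's study of the space of asymptotically stable vector fields \cite{k25}. As Kvalheim points out, the known homotopical tests see nothing beyond the index, so in even dimensions they cannot tell a source from a sink. In this paper we determine, for two large classes of systems, exactly what else there is to see.

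A \concept{feedback} of order $N\ge0$ is a pair $(u,g)$ of continuous maps on a punctured neighborhood of $0\in\R^n\times\R^N$. Its \concept{closed loop} is the vector field
\[
\dot x=f(x,u(x,z)),\qquad \dot z=g(x,z).
\]
The feedback is \concept{stabilizing} if the closed loop has a Lyapunov function, and \concept{continuous at the origin} if $(u,g)\to0$ there. Our first main result is

\begin{Th}\label{th:bracket}
Let $f=f_0+u_1f_1+\dots+u_mf_m$, where the $f_i$ are $C^\infty$ vector fields on $\R^n$ and the iterated Lie brackets of $f_1,\dots,f_m$ span $\R^n$ at every point. The following are equivalent.
\begin{enumerate}
\item[(i)] There is a stabilizing feedback.
\item[(ii)] There is a feedback whose closed loop is nowhere zero and has index $\pm1$ at the origin.
\item[(iii)] There is a globally stabilizing feedback that is $C^\infty$ away from the origin.
\end{enumerate}
If the $f_i$ are analytic, these are also equivalent to the index condition.
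\end{Th}

Nothing is assumed about the drift $f_0$ or the zeros of $f$, and for $m\geq2$ the hypothesis on the control vector fields is generic \cite{lobry}. So for these systems a nondegenerate source, saddle, or center is as good as a sink. The feedback in (iii) is ``almost smooth'' in the sense of \cite{sontag89}, and it may be unbounded near the origin.

Coron asked whether the index condition suffices for stabilization of a locally controllable analytic system by dynamic feedback that is continuous at the origin \cite[\S11.1]{coron07}. Here the right condition involves closed trajectories. Roughly, an \emph{$\varepsilon$-tether} of an equilibrium $e\ne0$ is a deformation of the constant trajectory at $e$, through closed trajectories of size at most $\varepsilon$, to one that meets $x=0$. A trajectory, equilibrium, or tether is \emph{regular} if the linearizations along it are controllable. Precise definitions are in section~\ref{sec:prelim}. Our second main result is

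\begin{Th}\label{th:tether}
Let \eqref{eq:sys} be analytic and continuously null controllable.
\begin{enumerate}
\item[(a)] If some stabilizing feedback is continuous at the origin, then for every $\varepsilon>0$ some equilibrium has an $\varepsilon$-tether.
\item[(b)] If for every $\varepsilon>0$ some equilibrium has a regular $\varepsilon$-tether, then there is a stabilizing feedback of order $n+2$ that is continuous at the origin and $C^\infty$ elsewhere.
\end{enumerate}
In particular, if all nonzero equilibria near the origin are regular, then the tether condition in (a) is necessary and sufficient, and order $n+2$ suffices whenever any order does.
\end{Th}

The last hypothesis says that the degeneracy at the origin is isolated. A dimension count suggests that it is typical, since equilibria depend on $m$ parameters and uncontrollable linear systems have codimension $m$.

Applications include a sign test for systems with one input fewer than states, and the stabilization of
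\begin{equation}\label{eq:coron}
\dot x_1=x_3^2(x_1-x_2),\qquad \dot x_2=x_3^2(x_2-x_3),\qquad \dot x_3=u,
\end{equation}
which Coron proposed as a candidate for a negative answer to his question \cite[\S11.1]{coron07}. A further example shows that the index condition cannot replace tethers in Theorem~\ref{th:tether}.

Earlier sufficient conditions for systems with uncontrollable linearization exploit special structure, such as planarity \cite{kawski} or homogeneous triangular form \cite{cp}. Artstein's exact criterion \cite{artstein} asks for a control Lyapunov function. We do not treat static feedback. For feedback continuous at the origin, we leave open the gap between (a) and (b) when there are nonregular equilibria near the origin.

\subsection{Outline of the proofs}

For Theorem~\ref{th:bracket} we double the variables and start from a stable linear flow. We conjugate it so that, wherever the new variables are at rest, it coincides with the closed loop given by (ii). This is the only place where the degree is used. Everywhere else the new variables move, so they can serve as clocks, and rapid oscillation supplies the missing directions as in \cite{kj,sl}.

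For Theorem~\ref{th:tether}(a) we revisit the deformation of a stable vector field through its time-$\tau$ maps \cite{kz,k25}. As in Nielsen theory, we follow the fixed points instead of counting them. For (b), we show that an equilibrium with a regular tether can be made a sink whose basin contains the origin and all much smaller equilibria. We then patch together a sequence of such sinks converging to the origin, cancelling each sink against a saddle.

\subsection{Organization}

Section~\ref{sec:prelim} fixes definitions. Section~\ref{sec:bracket} proves Theorem~\ref{th:bracket}. Sections~\ref{sec:nec} and~\ref{sec:suff}, which are independent of it, prove the two parts of Theorem~\ref{th:tether}. Section~\ref{sec:app} contains the applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lyapunov functions and the index}

Smooth means $C^\infty$, and $B_r$ is the closed ball of radius $r$ about $0\in\R^n$. A \concept{Lyapunov function} for a vector field $F$ is a continuous function $W$ that vanishes at the origin, is positive and smooth elsewhere, and satisfies $dW\cdot F<0$ there. Solutions starting near the origin then stay near it and tend to it, in finite or infinite time. If $F$ is continuous at the origin, the existence of $W$ is equivalent to asymptotic stability \cite{kurzweil}. A feedback is \concept{globally} stabilizing if it and $W$ are defined on the whole punctured space and $W$ is proper.

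We also use Wilson's theorem \cite[Thm~3.2]{wilson}, \cite[\S6]{fp}: an asymptotically stable compact invariant set $A$ of a smooth vector field has, on its basin, a smooth proper function $V\ge0$ that vanishes exactly on $A$ and has negative derivative along the field off $A$.

The \concept{index} of a nowhere-zero field $F$ is the degree of $F/|F|$ on small spheres about the origin. If $F=(F',F'')$ and $0$ is a regular value of $F''$ on such a sphere, then the index is, up to sign, the degree of $F'/|F'|$ on $\{F''=0\}$.

\subsection{The index condition}

Let $\Sigma_\varepsilon=\{(x,u): |x|<\varepsilon,\ f(x,u)\ne0\}$. The \concept{index condition} holds if for each $\varepsilon>0$ there are a stably framed boundary $L^{n-1}$ and a map $h\colon L\to\Sigma_\varepsilon$ such that $f\circ h/|f\circ h|$ has degree $\pm1$. Equivalently, $f$ maps the $(n-1)$st stable homotopy group of $\Sigma_\varepsilon$ onto that of $\R^n\setminus\{0\}$. Coron's version \cite[\S11.1]{coron07} also requires $|u|<\varepsilon$, so it implies this one.

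\subsection{Trajectories and tethers}

A \concept{trajectory} is a solution $(x,u)$ of \eqref{eq:sys} on an interval $[0,T]$ with $u$ bounded and measurable. Its \concept{size} is the essential supremum of $|(x,u)|$. Trajectories of bounded size are topologized by convergence of $T$, of $x(0)$, and of $u$ in $L^1$. Juxtaposition denotes concatenation. A \concept{loop} is a trajectory with $x(T)=x(0)$. An \concept{equilibrium} is a zero $e=(x_e,u_e)$ of $f$.

A trajectory is \concept{regular} if the linearized system along it is controllable. This condition is open, and it holds if it holds for a subsegment. An equilibrium is regular if its constant trajectories are.

Let $\gamma$ be regular. Apply the implicit function theorem to an $n$-dimensional space of control variations. For $\gamma'$ near $\gamma$ and $p,q$ near the endpoints of $\gamma$, this gives a trajectory
\begin{equation}\label{eq:steer}
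c(\gamma';p,q)\quad\text{from $p$ to $q$}
\end{equation}
that is continuous in its arguments, has control uniformly close to that of $\gamma'$, and equals $\gamma'$ when $p,q$ are the endpoints of $\gamma'$.

The system is \concept{continuously null controllable} if there is a continuous family of trajectories $\sigma_x$ from $x$ to $0$, of a common duration and defined for $x$ near $0$, such that
\[
\mu(\delta):=\sup_{|x|\le\delta}\operatorname{size}(\sigma_x)\to0\quad\text{as }\delta\to0.
\]
This is Coron's continuous reachability \cite{coron95}, required for one duration only.

\begin{Def}
An \concept{$\varepsilon$-tether} of an equilibrium $e\neq0$ is a connected set of loops of size at most $\varepsilon$ such that
\begin{itemize}
\item it contains a constant loop at $e$ and a loop that meets $x=0$, and
\item each member is regular or is constant at a nonzero equilibrium.
\end{itemize}
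It is \concept{regular} if all members are regular.
\end{Def}

\section{Bracket-generating systems}\label{sec:bracket}

This section proves Theorem~\ref{th:bracket}. Section~\ref{sub:twist} contains the topological step, section~\ref{sub:osc} the analytic step, and section~\ref{sub:ic} the comparison with the index condition.

\subsection{Twisting a linear flow}\label{sub:twist}

\begin{Lem}\label{lem:twist}
Let $d\ge2$ and let $F$ be a smooth nowhere-zero vector field on $\R^d\setminus\{0\}$ of index $(-1)^d$. There is a smooth vector field $G=(\eta,h)$ on $(\R^d\times\R^d)\setminus\{0\}$, with a proper Lyapunov function, such that $h(y,w)\neq0$ for $y\ne w$ and $\eta(y,w)=F(y)$ near the diagonal.
\end{Lem}

\begin{proof}
By Hopf's theorem there is a smooth homotopy $X_s$ of nowhere-zero fields from $X_0(y)=-y$ to $X_1=F$. Put $A_s=(\partial_sX_s)X_s^{\mathsf T}/|X_s|^2$, so that $\partial_sX_s=A_sX_s$. Let $\beta$ be a smooth function equal to $1$ near $0$ and to $0$ on $[\frac12,\infty)$. For $w\ne0$, let $\phi_w$ be the time-one map of the $s$-dependent field
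\[
y\mapsto\beta(|y-w|/|w|)\,A_s(w)(y-w).
\]
Then $\phi_w$ is supported in $\{|y-w|\le|w|/2\}$, fixes $w$, and satisfies $D\phi_w(w)(-w)=F(w)$. With $\phi_0$ the identity, $\Psi(y,w)=(\phi_w(y),w)$ is a homeomorphism of $\R^{2d}$ and a diffeomorphism off the origin.

The linear field $(-y,\,y-w)$ has the Lyapunov function $Q=|y|^2+|w|^2$. Its pushforward $(\eta,h)$ under $\Psi$ has the proper Lyapunov function $W=Q\circ\Psi^{-1}$. Moreover $h=\phi_w^{-1}(y)-w$ vanishes only on the diagonal, and $\eta(w,w)=F(w)$. Hence $dW\cdot(F(y),h)<0$ near the diagonal. This inequality is convex in the vector field, so we may use a cutoff to replace $\eta$ by $F(y)$ near the diagonal.
\end{proof}

\subsection{Eliminating brackets}\label{sub:osc}

The next lemma is a Lyapunov form of the classical approximation of a bracket by oscillations. The phase is a function of the state rather than of time.

\begin{Lem}\label{lem:osc}
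Let $U$ be a relatively compact open subset of a manifold. Suppose $G=G'+v[A,B]$ satisfies $GW<0$, where $v$ has compact support in $U$ and all data are smooth. Suppose a smooth function $\ell$ satisfies $A\ell=B\ell=0$ and $\omega:=G\ell>0$ on $U$. Then there are smooth functions $a$, $b$, and $W'-W$, compactly supported in $U$ and with $W'-W$ as uniformly small as desired, such that $(G'+aA+bB)W'<0$.
\end{Lem}

\begin{proof}
Let $\chi$ have compact support in $U$ and equal $1$ near the support of $v$. Put $P=(2v/\omega)A$ and $Q=\chi B$. Then $\frac\omega2[P,Q]=v[A,B]-a_0A$ for a function $a_0$ supported in the support of $v$. Put $G''=G'+a_0A$, $Z_\theta=\cos\theta\,P+\sin\theta\,Q$, and
\[
W_1=-\sin\theta\,PW+\cos\theta\,QW .
\]
Then $Z_\theta W+\partial_\theta W_1=0$, and the mean of $Z_\theta W_1$ over $\theta$ is $\frac12[P,Q]W$. So there is a $\theta$-periodic $W_2$, compactly supported in $U$, with $Z_\theta W_1+\partial_\theta W_2=\frac12[P,Q]W$.

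Substitute $\theta=\ell/\epsilon^2$ and set
\[
G_\epsilon=G''+\epsilon^{-1}\omega Z_\theta,\qquad W'=W+\epsilon W_1+\epsilon^2W_2 .
\]
The field $G_\epsilon$ has the required form, and $G_\epsilon\theta=\omega/\epsilon^2$ on $U$. Therefore
\[
G_\epsilon W'=G''W+\tfrac\omega2[P,Q]W+O(\epsilon)=GW+O(\epsilon).
\]
The error is uniform and supported in a fixed compact set, so any small $\epsilon$ works.
\end{proof}

\subsection{From the index condition to a feedback}\label{sub:ic}

\begin{Lem}\label{lem:ic}
If $f$ is analytic and affine in $u$, then the index condition is equivalent to (ii).
\end{Lem}

\begin{proof}
Given (ii), perturb $g$ to be smooth and transverse to $0$ on a small sphere. Its zero set there is a framed boundary, which maps to $\Sigma_\varepsilon$ with the required degree. This is Coron's argument.

Conversely, the part of $\Sigma_1$ where $x\ne0$ is globally subanalytic. By Hardt triviality \cite{dm}, the function $|x|$ on it is a trivial fibration over $(0,\varepsilon)$ for small $\varepsilon$. Take a smooth $h\colon L\to\Sigma_\varepsilon$ as in the index condition. As $\dim L<n$, we may assume that it avoids $x=0$. Then $h=h_1$ extends to a homotopy $h_r\colon L\to\Sigma_\varepsilon$, $0<r\le1$, whose $x$-component tends uniformly to $0$ as $r\to0$.

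For large $N$, embed a framed manifold bounded by $L$ in $S^{N-1}$. The Pontryagin construction \cite[\S7]{milnor}, applied on the complement of a tubular neighborhood of $L$, gives a smooth map $H\colon S^{N-1}\to\R^{N-n}$ having $0$ as a regular value and $H^{-1}(0)=L$ as framed manifolds. Extend $H$ homogeneously to $\R^N$. Let $\hat x$ be a continuous function on the unit ball, smooth on the unit sphere, with $\hat x(0)=0$ and with $\hat x(rl)$ equal to the $x$-component of $h_r(l)$ for $l\in L$. Put
\[
g(x,z)=(H(z),\ \hat x(z)-x),\qquad |z|\le1.
\]
Apart from the origin, the zeros of $g$ are the points $(\hat x(rl),rl)$. Define $u$ there to be the $u$-component of $h_r(l)$, and extend it continuously. The closed loop is nowhere zero. Computing its degree on the boundary of $\{|x|\le R,\ |z|\le1\}$ for large $R$ shows that its index is $\pm1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:bracket}}

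Clearly (iii) implies (i). A closed loop with a Lyapunov function becomes continuous at the origin after multiplication by a positive function, so it has index $\pm1$ \cite[\S52]{kz}. Thus (i) implies (ii). By Lemma~\ref{lem:ic}, it remains to deduce (iii) from (ii).

Let $\chi(x,z)\in[0,1]$ be a bump function equal to $1$ near the origin and supported in the neighborhood on which the given feedback is defined. Add a variable $s$ with
\[
\dot s=\pm\chi s+1-\chi .
\]
The set $\Gamma$ where $\dot s=0$ is closed in $\R^d$, $d=n+N+1$, and it is a graph over $\{\chi>0\}$. Extend $(u,g)$ continuously from $\Gamma\setminus\{0\}$ to $\R^d\setminus\{0\}$. The new closed loop is nowhere zero, and for the right choice of sign its index is $(-1)^d$. Both properties survive a fine smooth approximation of the feedback. Call the resulting closed loop $F$ and its control $u_F$.

Apply Lemma~\ref{lem:twist}, with $y=(x,z,s)$, and regard $(z,s,w)$ as the state of the controller. The field $G$ is a globally stabilizing closed loop, except that its $x$-component $\eta_x$ need not have the form $f(x,u)$. It does have this form near the diagonal. So there is a smooth $u$, obtained by cutting off $u_F$, such that $\eta_x-f(x,u)$ vanishes near the diagonal.

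Cover the support of this difference by a locally finite family of relatively compact open sets $U_j\subset\R^{2d}\setminus\{0\}$. Since $h\neq0$ on this support, we may arrange that on each $U_j$
\begin{itemize}
\item some linear function $\ell_j(w)$ satisfies $G\ell_j>0$, and
\item some $n$ iterated brackets of $f_1,\dots,f_m$ form a basis of $\R^n$.
\end{itemize}
A partition of unity expresses $\eta_x-f(x,u)$ as a locally finite sum of terms $vB$, where $B$ is such a bracket and $v$ is compactly supported in some $U_j$.

If $B$ has length at least two, Lemma~\ref{lem:osc} with $\ell=\ell_j$ replaces $vB$ by two terms involving shorter brackets and supported in $U_j$. It does not change $h$, so the $\ell_j$ remain available. Finitely many steps remove all brackets of length at least two belonging to $U_j$, and terms of length one are absorbed into $u$. Treat the $U_j$ in turn, keeping the Lyapunov function between one half and twice the original one. The process is locally finite, and its limit is a smooth globally stabilizing feedback. \qed

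\section{Tethers are necessary}\label{sec:nec}

This section proves Theorem~\ref{th:tether}(a). Here and in the next section, \eqref{eq:sys} is analytic and continuously null controllable. We first need a simple case of the existence of nonsingular controls \cite{sontag92}.

\begin{Lem}\label{lem:regular}
For every $\varepsilon>0$ there are $\delta,s_0>0$ and a control $\bar u$ such that, for all $x\in B_\delta$ and $0<s\le s_0$, the trajectory from $x$ with control $\bar u|_{[0,s]}$ is regular and has size less than $\varepsilon$.
\end{Lem}

\begin{proof}
For $x$ in a small ball, approximate the controls of $\sigma_x$ in $L^1$ by polynomials of bounded degree that depend continuously on $x$ and obey the same uniform bound. Let $E$ send a polynomial control to the initial point of the trajectory that ends at $0$. The composite of the two maps is close to the identity, so by Brouwer's theorem the image of $E$ has interior points. By Sard's theorem $E$ has a regular point. Thus some small polynomial control has a regular trajectory ending at $0$.

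An analytic linear system that is controllable on one interval is controllable on all subintervals of its domain. Hence the continuation $\bar u$ of this polynomial past the final time gives a regular trajectory from $0$ on a short interval $[0,s_0]$. By openness the same holds from nearby points, and by analyticity it holds on every $[0,s]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tether}(a)]
Fix $\varepsilon$, take $\delta,s_0,\bar u$ from Lemma~\ref{lem:regular}, and let $W$ be a Lyapunov function for the given closed loop. Choose a compact sublevel set $P=\{W\le c_1\}$ on which $|x|\le\delta$ and $|(x,u)|<\varepsilon$, and a closed ball $B\subset\interior P$ about the origin. For $0\le\theta\le1$, let $S^\theta$ move $x$ along $\sigma_x$ for the fraction $\theta$ of its duration and multiply $z$ by $1-\theta$. Choose $0<c_2<c_1$ so small that, on $\{W\le c_2\}$, every $S^\theta$ takes values in $B$ and $\sigma_x$ has size less than $\varepsilon$.

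Approximate the feedback on $P$ by a smooth one for which $W$ still decreases on $\{c_2\le W\le c_1\}$. By Sard's theorem we may assume that $(u,g)$ has no zero on $\{x=0\}$. Let $\Phi$ be the new flow. For small $\tau_0>0$, all fixed points of $\Phi^{\tau_0}$ in $P$ are zeros of the closed loop, since Lipschitz fields have no short periodic orbits \cite{yorke}. Choose $\tau_1>\tau_0$ with $\Phi^{\tau_1}(P)\subset\{W\le c_2\}$.

Let $\psi^s$ apply $\bar u$ for time $s$, leaving $z$ fixed. Decrease $s_0$ so that $\psi^s$ maps the compact set $\Phi^{\tau_0}(P)\cup B$ into $\interior P$ for $s\le s_0$. Concatenate the homotopies
\[
\psi^s\Phi^{\tau_0}\ \ (0\le s\le s_0),\qquad
\psi^{s_0}\Phi^{\tau}\ \ (\tau_0\le\tau\le\tau_1),\qquad
\psi^{s_0}S^\theta\Phi^{\tau_1}\ \ (0\le\theta\le1).
\]
All these maps send $P$ into $\interior P$, and the last one is constant, so its fixed point index is $1$. By the Leray--Schauder continuation principle \cite{ls}, a connected set of fixed points of the homotopy meets both of its ends.

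Each fixed point determines, continuously, a loop of \eqref{eq:sys} of size less than $\varepsilon$. At the start of the homotopy these loops are constant. Their equilibria are nonzero, because $g=0$ there. All later loops contain a segment with control $\bar u$, so they are regular. At the end, the loop meets $x=0$. We have found an $\varepsilon$-tether.
\end{proof}

\section{Tethers are sufficient}\label{sec:suff}

This section proves Theorem~\ref{th:tether}(b). Section~\ref{sub:basins} turns an equilibrium with a regular tether into a sink with a large basin. Section~\ref{sub:patch} patches two such sinks, and section~\ref{sub:limit} passes to the limit.

\subsection{Tethered equilibria have large basins}\label{sub:basins}

\begin{Lem}\label{lem:based}
If $e$ has a regular $\varepsilon$-tether with $\varepsilon$ small, there is a trajectory $\rho$ from $0$ to $x_e$ such that a constant loop at $e$ is homotopic to $\sigma_{x_e}\rho$ through loops based at $x_e$ of size at most $\mu(2\varepsilon)$.
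\end{Lem}

\begin{proof}
Write $\simeq$ for based homotopy through loops of size less than $2\varepsilon$. Say that a loop $\gamma$ has property $(*)$ if $\gamma^k\simeq\gamma_*$ for some $k\geq1$ and some loop $\gamma_*$ that meets $x=0$. We claim that $(*)$ is locally constant on the tether.

Let $\gamma'$ be a member close to the member $\gamma$, with base points $p'$ and $p$. In the notation of \eqref{eq:steer}, put $a=c(\gamma;p,p')$ and $b=c(\gamma;p',p)$. Moving the junction point gives $ab\simeq\gamma^2$ and $ba\simeq c(\gamma;p',p')^2$. Interpolating linearly between the durations, initial points, and controls of $\gamma$ and $\gamma'$ gives $c(\gamma;p',p')\simeq c(\gamma';p',p')=\gamma'$. Therefore
\[
\gamma^{2k+2}\simeq a(ba)^kb\simeq a\,\gamma'^{\,2k}\,b
\qquad\text{and similarly}\qquad
\gamma'^{\,2k+2}\simeq b\,\gamma^{2k}a .
\]
This proves the claim.

By connectedness, a constant loop at $e$ is homotopic to a loop $\alpha\rho$, where $\alpha$ ends at $0$. Since $\sigma_0$ rests at the origin, $\alpha\rho\simeq\alpha\sigma_0\rho$. Finally, let $\alpha_t$ be the initial segment of $\alpha$ of duration $t$, with endpoint $x(t)$. As $t$ decreases to $0$, the loops $\alpha_t\sigma_{x(t)}\rho$ deform $\alpha\sigma_0\rho$ to $\sigma_{x_e}\rho$, and their sizes are at most $\mu(2\varepsilon)$.
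\end{proof}

\begin{Lem}\label{lem:stage}
Let $e$ be as in Lemma~\ref{lem:based} and let $\zeta>0$. Let $\kappa$ be an affine static feedback with $\kappa(x_e)=u_e$ that makes $x_e$ exponentially stable. There is a smooth pair $(u,g)$ on $\R^n\times\R^{n+1}$, equal to $(\kappa(x),-z)$ near $(x_e,0)$, such that every closed-loop solution starting in $B_{2\varepsilon}\times\{0\}$ converges to $(x_e,0)$ and satisfies
\[
|x|,|u|<2\mu(2\varepsilon),\qquad |z|<\zeta .
\]
\end{Lem}

\begin{proof}
\emph{Open-loop controls.} Write each control as $u=\kappa(x)+v$, and set $v=0$ after its trajectory ends. Let $v^\lambda$, $0\le\lambda\le1$, correspond to the homotopy of Lemma~\ref{lem:based}, with $v^0=0$. Let $\bar v_y$ correspond to $\sigma_y\rho$, so that $\bar v_{x_e}=v^1$. For small $\eta>0$ and $y\in B_{2\varepsilon}$, define
\[
v_y=\begin{cases}v^{\lambda(y)},&|y-x_e|\le3\eta,\\ \bar v_{\pi(y)},&|y-x_e|\ge3\eta.\end{cases}
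\]
Here $\lambda$ is continuous, vanishes for $|y-x_e|\le2\eta$, and equals $1$ for $|y-x_e|=3\eta$. The continuous map $\pi$ collapses the ball $|y-x_e|\le3\eta$ radially to $x_e$ and is the identity for $|y-x_e|\ge4\eta$.

Let $x(y,t)$ solve $\dot x=f(x,\kappa(x)+v_y(t))$ with $x(y,0)=y$. For small $\eta$, each such solution stays uniformly close to one of the trajectories above, all of which end at $x_e$. So it converges to $x_e$ and obeys the stated bounds on $x$ and $u$. These properties survive a fine mollification in $(y,t)$, which changes $v_y$ little in $L^1$ and replaces $u$, up to a small error, by averages of nearby values. We may thus assume that $v$ is smooth and vanishes if $|y-x_e|\le\eta$ or $t\ge T_0$.

\emph{Embedding the solutions.} Let $q$ be a quadratic Lyapunov function for $\kappa$ at $x_e$. Choose $c>0$ so small that, on $\{q\le c\}$, the function $q$ decreases under $\kappa$, the stated bounds hold, and $|x-x_e|<\eta/8$. Choose $0<t_1<T_0<T_1<T$ such that $|x(y,t)-y|<\eta/8$ for $t\le t_1$, and $q(x(y,t))<c$ for $t\ge T_1$. Let $\beta\colon[0,T]\to[0,1]$ be smooth and vanish only at $0$, with
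\[
\beta\ge\tfrac12\text{ on }[t_1,T_1],\qquad \beta'<0\text{ on }[t_1,T],\qquad 3\varepsilon\beta(T)<\eta/4 .
\]
Then
\[
\iota(y,t)=\bigl(x(y,t),\ t,\ \beta(t)(y-x_e)\bigr)
\]
embeds $B_{2\varepsilon}\times[0,T]$ in $\R^n\times\R^{n+1}$. Put
\[
D=[-1,T+1]\times B_{\eta/4},\qquad R=\{q\le c\}\times D .
\]
Then $\iota(y,T)\in\interior R$ for all $y$.

Suppose $\iota(y,t)\in R$. If $t\le t_1$, then $|y-x_e|<\eta/4$. If $t_1\le t\le T_1$, then $|y-x_e|\le\eta/2$. In these cases, and also if $t\ge T_1$, the function $v$ vanishes near $(y,t)$. Moreover, if $\iota(y,t)\in\{q\le c\}\times\partial D$, then $t>t_1$, so the $z$-component of $\partial_t\iota$ points strictly into $D$. A partition of unity therefore gives a smooth pair $(u,g)$ such that
\begin{itemize}
\item the curves $\iota(y,\cdot)$ are closed-loop solutions with control $\kappa(x)+v_y$,
\item $u=\kappa(x)$ on $R$, and
\item $g$ points strictly into $D$ along $\{q\le c\}\times\partial D$.
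\end{itemize}
So $R$ is forward invariant, and all solutions from $B_{2\varepsilon}\times\{0\}$ enter it.

\emph{Creating the sink.} For some $\theta_0<1$, the field $g$ points strictly into $\theta D$ along $\{q\le c\}\times\partial(\theta D)$ whenever $\theta_0\le\theta\le1$. The field $-z$ does too. Replace $g$ by $(1-\chi)g-\chi z$, where $0\le\chi\le1$ is supported in $\interior R$ and equals $1$ on $\{q\le c/2\}\times\theta_0D$. Every solution in $R$ now enters this smaller set and converges to $(x_e,0)$. Rescaling $z$ gives the bound $|z|<\zeta$.
\end{proof}

\subsection{Patching}\label{sub:patch}

Assume the hypothesis of Theorem~\ref{th:tether}(b). The regular nonzero equilibria form a semianalytic set. By its local conic structure \cite{dm}, near the origin it has finitely many components, and each of them meets every small ball $\{|e|\le\varepsilon\}$ in a path-connected set. One component contains equilibria with regular $\varepsilon$-tethers for arbitrarily small $\varepsilon$. Adjoining paths of constant loops shows that \emph{every} $e$ in this component with $|e|\le\varepsilon$ has a regular $\varepsilon$-tether. By curve selection, the component contains a smooth arc $e(r)$ with $e(r)\to0$ as $r\to0$. Choose affine stabilizing feedbacks $\kappa_r$ at $e(r)$ depending smoothly on $r$, for example by solving the Riccati equation.

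Choose small $\varepsilon_k\downarrow0$ such that $\nu_k:=2\mu(2\varepsilon_k)$ satisfies $\nu_{k+1}\le\varepsilon_k$. Choose $r_k\downarrow0$ with $|e(r)|\le\varepsilon_{k+1}$ for $r\le r_k$. Write $\xi=(x,z)\in\R^n\times\R^{n+1}$ and
\[
\Omega_k=\{|x|<\nu_k,\ |z|<\zeta_k\}.
\]
Given $\zeta_k$, Lemma~\ref{lem:stage} provides a closed loop $F_k$, with control $u_k$ and sink $p_k=(x_{e(r_k)},0)$. Let $\mathcal B_k$ be the basin of $p_k$ within $\Omega_k\cap\{|u_k|<\nu_k\}$. It is open and contains $B_{2\varepsilon_k}\times\{0\}$. So we can choose $\zeta_{k+1}<\zeta_k/2$ with
\[
p_k\in\Omega_{k+1},\qquad \overline{\Omega}_{k+1}\subset\mathcal B_k .
\]

For each $k$, form a smooth path of feedbacks indexed by $0\le\lambda\le1$. First run through $(\kappa_r,-z)$ from $r=r_k$ to $r=r_{k+1}$, and then interpolate linearly to the feedback of $F_{k+1}$. Denote the controls by $u'_\lambda$, the closed loops by $F'_\lambda$, and their exponentially stable sinks by $p'_\lambda$. Then $F'_1=F_{k+1}$, and the feedback for $\lambda=0$ agrees with that of $F_k$ near $p'_0=p_k$.

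Traversing the path forward and back, we may let $\lambda$ range over a circle. As in \cite{k25}, apply Wilson's theorem to the field $(F'_\lambda,0)$ on $\{\xi\in\Omega_{k+1},\ |u'_\lambda|<\nu_{k+1}\}$. It gives a smooth function $V'_\lambda(\xi)\geq0$, proper on the joint basin, that vanishes exactly at the sinks and otherwise decreases along $F'_\lambda$. Set $V'_\lambda=+\infty$ off the basin. Put $V_{k+1}=V'_1$, and obtain $V_1$ directly from Wilson's theorem. Thus $V_k$ is proper on $\mathcal B_k$.

We now add one more controller variable $s$. A smooth pair $(W,u)$ of functions of $(x,z,s)$ is \concept{good} at a point if
\[
\partial_{(z,s)}W\ne0\qquad\text{or}\qquad\partial_xW\cdot f(x,u)<0
\]
there. Equivalently, some choice of $(\dot z,\dot s)$ makes $W$ decrease. The pair $(V_k+s^2,u_k)$ is good except at $(p_k,0)$. The next lemma takes a smoothed minimum of two Lyapunov functions, arranged so that the old sink cancels the saddle that would separate it from the new one.

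\begin{Lem}\label{lem:patch}
Let $c=\max V_k(\overline\Omega_{k+1})$ and $C_k=c+3+(c+5)^2$. For any $C>0$, the pair $(V_k+s^2,u_k)$ can be changed on a compact subset of $\{V_k+s^2<C_k\}$ to a pair $(W,u)$ with $|u|<\nu_k$ that is good except at $(p_{k+1},2)$. Moreover, with $\tilde s=4\sqrt{C+1}\,(s-2)$, there is $M>0$ such that
\[
W=\text{const}+M(V_{k+1}+\tilde s^2),\quad u=u_{k+1}\qquad\text{on }\{V_{k+1}+\tilde s^2\le C+1\}.
\]
\end{Lem}

\begin{proof}
Let $\gamma\colon[0,\infty)\to[0,c+1]$ be smooth, with $-1\le\gamma'\le0$, $\gamma(v)=c+1-v$ for $v\le c$, and $\gamma(v)=0$ for $v\ge c+2$. Let $\alpha\colon\R\to[0,1]$ be smooth, supported in $[\frac12,c+5]$, nondecreasing for $s\le3$, and equal to $1$ on $[1,3]$, with $\alpha'\ge-1/(c+1)$. Put
\[
W_0=V_k+s^2+\alpha(s)\gamma(V_k)\ \geq0 .
\]
Then $\partial_sW_0$ has the sign of $s$, and $d_\xi W_0$ is a nonnegative multiple of $dV_k$. On $\Omega_{k+1}\times[1,3]$, the function $W_0$ is independent of $\xi$. Let $\bar W$ be the maximum of $W_0$ on $\overline\Omega_{k+1}\times[-1,3]$.

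Let $O\subset\Omega_{k+1}$ be an open neighborhood of $p_k$ on which the feedbacks of $F_k$ and $F'_0$ agree. Choose $M$ with $MV'_0>\bar W+4$ outside $O$. Let $\lambda(s)\in[0,1]$ be smooth, equal to $0$ for $s\le1$ and to $1$ for $s\ge\frac32$. Let $h$ be smooth on $[-1,3]$, with $h'<0$ for $s<2$ and $h'>0$ for $s>2$, and with
\begin{gather*}
h(-1),\,h(3)>\bar W+1,\qquad h(0)=-2,\\
h(s)=-3+M(\tilde s^2-C-1)\quad\text{for }|s-2|\le\tfrac14 .
\end{gather*}
Put $W_1=MV'_{\lambda(s)}+h(s)$ for $s\in[-1,3]$, and $W_1=+\infty$ otherwise. The set $S=\{W_1\le W_0+1\}$ is a compact subset of $\Omega_{k+1}\times(-1,3)$. Since $h\ge-3$ for $s\le1$, points of $S$ with $s\le1$ have $\xi\in O$.

Let $\vartheta$ be smooth, with $0\le\vartheta'\le1$, $\vartheta(t)=0$ for $t\le-1$, and $\vartheta(t)=t$ for $t\ge1$. Define
\[
W=W_0-\vartheta(W_0-W_1),\qquad u=u_k+\psi\,(u'_{\lambda(s)}-u_k).
\]
Here $0\le\psi\le1$ equals $1$ on $S$ and is supported so near $S$ that $u=u_k$ for $s\le1$ and $|u|<\nu_k$. Then
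\[
dW=(1-b)\,dW_0+b\,dW_1,\qquad b=\vartheta'(W_0-W_1),
\]
and $b=0$ off $S$. On $\{V_{k+1}+\tilde s^2\le C+1\}$ we have $W_1\le-3$, so $W=W_1$ has the stated form. It remains to check goodness, and there are three cases.

Suppose $b=0$. If $s\ne0$, then $\partial_sW\ne0$. If $s=0$, then $F_k$ decreases $W$ unless $\xi=p_k$. But $W_1(p_k,0)=-2$, so $b=1$ at that point.

Suppose $b>0$ and $\xi\neq p'_{\lambda(s)}$. Then $F'_{\lambda(s)}$ strictly decreases $W_1$. It does not increase $W_0$, because either $s\ge1$ and $W_0$ is independent of $\xi$, or $\xi\in O$ and $F'_0=F_k$.

Suppose $b>0$ and $\xi=p'_{\lambda(s)}$. This point minimizes $V'$ jointly in $(\xi,\lambda)$, so $W_1=h(s)$ and $\partial_sW_1=h'(s)$. If $s<0$ or $s>2$, then $h'$ and $\partial_sW_0$ have the same sign, so $\partial_sW\ne0$. If $0\le s\le2$, then $h\le-2$ and $b=1$, so $\partial_sW=h'(s)$ vanishes only for $s=2$.
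\end{proof}

\subsection{Proof of Theorem~\ref{th:tether}(b)}\label{sub:limit}

Put $s_1=s$ and $s_{k+1}=4\sqrt{C_{k+1}+1}\,(s_k-2)$. The compact sets
\[
R_k=\{V_k+s_k^2\le C_k\}
\]
satisfy $R_{k+1}\subset\interior R_k$. Their $\xi$-projections lie in $\Omega_k$, and their widths in $s$ decrease geometrically. So they shrink to a point, which we move to the origin by translating $s$.

Apply Lemma~\ref{lem:patch} for $k=1,2,\dots$ in turn, in the coordinate $s_k$, with $C=C_{k+1}$, and up to increasing affine changes of the values of $W$. The result is a pair $(W,u)$ that is smooth and good on $R_1\setminus\{0\}$. It satisfies $|u|<\nu_k$ on $R_k$, so $u\to0$ at the origin.

The function $W$ takes a constant value $m_k$ on $\partial R_k$ and smaller values just inside. A good function has no critical points. Hence $m_{k+1}<m_k$, and $m_{k+1}\le W\le m_k$ on $R_k\setminus\interior R_{k+1}$. It follows that $e^W-\lim_ke^{m_k}$ extends continuously by $0$ to the origin and is positive elsewhere.

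Rename $(z,s)$ as $z\in\R^{n+2}$, and again write $\xi=(x,z)$. By goodness and a partition of unity, there is a smooth function $K>0$ such that $W$ decreases along the closed loop $F$ of $(u,-K\partial_zW)$. This feedback is stabilizing.

To make it continuous at the origin, choose a smooth function $\chi>0$ on $(0,\infty)$ with $\chi'>0$, decaying so fast at $0$ that
\[
(\chi+\chi')(|\xi|)\,|F(\xi)|\to0\qquad\text{as }\xi\to0 .
\]
The map $(x,z)\mapsto(x,\chi(|\xi|)z)$ is a homeomorphism between neighborhoods of the origin and a diffeomorphism away from it. It preserves $x$, so it carries our feedback to another stabilizing feedback. In the new coordinates $|\dot z|\le(\chi+\chi'|\xi|)|F|$, which tends to $0$. \qed

\section{Applications}\label{sec:app}

\subsection{Systems with one missing input}

\begin{Co}
In Theorem~\ref{th:bracket}, suppose that the $f_i$ are analytic, $m=n-1$, and $f_1,\dots,f_m$ are independent at the origin. Then the system has a globally stabilizing feedback if and only if $\varphi=\det(f_0,f_1,\dots,f_m)$ takes both signs in every neighborhood of the origin.
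\end{Co}

\begin{proof}
In a suitable moving frame near the origin, $f=(v,\varphi(x))$, where $v\in\R^{n-1}$ is a translate of $u$. The change of frame does not affect degrees, up to sign. If $\varphi$ does not change sign, then $f$ omits a direction and all degrees vanish. Otherwise, take the product of a ball in $v$ with a short path from $\{\varphi<0\}$ to $\{\varphi>0\}$. On its boundary $f$ has degree $\pm1$.
\end{proof}

For instance, consider Brockett's integrator with an analytic drift,
\[
\dot x_1=u_1,\qquad\dot x_2=u_2,\qquad\dot x_3=x_1u_2-x_2u_1+\varphi(x).
\]
It is stabilizable exactly when $\varphi$ changes sign near $0$. The destabilizing term $\varphi=x_3$ makes it stabilizable.

\subsection{Coron's candidate}

We use a standard scaling argument. Let $\Delta_\epsilon$ be a diagonal matrix of positive powers of $\epsilon$ such that
\[
f^\epsilon(x,u)=\Delta_\epsilon^{-1}f(\Delta_\epsilon x,\epsilon u)
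\]
is polynomial in $(\epsilon,x,u)$. Suppose that $f^0$ has a regular loop based at the origin. By the implicit function theorem, there are $\eta>0$ and a continuous family of controls $v(\epsilon,y)$ steering $f^\epsilon$ from $y$ to $0$ for $\epsilon,|y|\le\eta$. For small $x\ne0$, define $\epsilon$ by $|\Delta_\epsilon^{-1}x|=\eta$ and use the control $\epsilon v(\epsilon,\Delta_\epsilon^{-1}x)$. This shows that \eqref{eq:sys} is continuously null controllable. Taking $y=0$ gives regular loops based at the origin of size $O(\epsilon)$.

\begin{Co}
System \eqref{eq:coron} has a stabilizing feedback of order $5$ that is continuous at the origin.
\end{Co}

\begin{proof}
With $\Delta_\epsilon=\operatorname{diag}(\epsilon^5,\epsilon^3,\epsilon)$, we have $f^0=(-x_3^2x_2,\,-x_3^3,\,u)$. Let $x_3=\sin t$ on $[0,2\pi]$ and $x_3=-\sin t$ on $[2\pi,4\pi]$. By oddness this gives a loop at the origin. An adjoint solution $p$ annihilating all control variations has $p_1$ constant and $2p_1x_2+3p_2x_3=0$ wherever $x_3\ne0$. Letting $t\to\pi$ gives $p_1=0$, and then $p=0$. So the loop is regular. Hence \eqref{eq:coron} is continuously null controllable and has a loop at the origin of size $O(\epsilon)$, with $x_3=\phi_*$ nonconstant and with period $T=4\pi$.

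Let $x_3=\phi\not\equiv0$ be Lipschitz and $T$-periodic. In the time $d\tau=\phi^2dt$, the remaining equations are $x_2'=x_2-\phi$ and $x_1'=x_1-x_2$. They have a unique periodic solution. It depends continuously on $\phi$, and each component is bounded by $\sup|\phi|$. The functions $\phi=(1-\lambda)\epsilon+\lambda\phi_*$ therefore give a path of loops of size $O(\epsilon)$. It runs from the equilibrium at $x=(\epsilon,\epsilon,\epsilon)$ to a loop through the origin.

We claim that these loops, traversed twice, are regular. Otherwise there is a nonzero adjoint solution with $p_3\equiv0$. It satisfies $p_1'=-p_1$ and $p_2'=p_1-p_2$, so $p_2=(c_1\tau+c_2)e^{-\tau}\not\equiv0$. Put $S=p_1(x_1-x_2)+p_2x_2$. Then $S'=\phi p_2'$, and $p_3\equiv0$ gives $2S=3p_2\phi$ wherever $\phi\ne0$. Differentiating shows that $\phi^3p_2$ is constant on each component of $\{\phi\ne0\}$. The constant is nonzero, so $\phi$ never vanishes. Then $p_2$ takes equal values at $t=0,T,2T$. This is impossible, since $p_2$ has at most one critical point in $\tau$.

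Thus Theorem~\ref{th:tether}(b) applies.
\end{proof}

\subsection{The index does not detect tethers}

Consider the system
\begin{equation}\label{eq:ex}
\begin{aligned}
\dot x_1&=u,& \dot x_3&=x_2^5+x_2x_3^4,\\
\dot x_2&=x_1,& \dot x_4&=x_2^3+x_1^4+x_2^2x_3^2+x_4^2-x_3^{20}.
\end{aligned}
\end{equation}
With $\Delta_\epsilon=\operatorname{diag}(\epsilon,\epsilon,\epsilon^5,\epsilon^3)$, we have $f^0=(u,x_1,x_2^5,x_2^3)$. Any nonzero smooth $x_2$ that is compactly supported in $(0,T)$ and odd about $T/2$ gives a loop of $f^0$. It is regular because $x_2^2$ and $x_2^4$ are linearly independent. So \eqref{eq:ex} is continuously null controllable, and also small-time locally controllable, since $T$ is arbitrary.

Its equilibria are given by $u=x_1=x_2=0$ and $x_4=\pm x_3^{10}$, and the nonzero ones are regular. A small sphere linking them verifies the index condition, even with $|u|<\varepsilon$. We show that none of them has an $\varepsilon$-tether for small $\varepsilon$. By Theorem~\ref{th:tether}(a), no stabilizing feedback is then continuous at the origin.

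Write $y=x_2$ and $r=x_3$. Consider a small loop, extended periodically, on which $|y|\le r^2/2$. Then $|\dot r|\le2|y|r^4\le r^6$. So either $r\equiv0$, in which case the loop rests at the origin, or $r$ never vanishes. In the second case put $q=x_4/r^{10}$. Since
\[
y^3+y^2r^2\ge\tfrac12y^2r^2
\qquad\text{and}\qquad
20|q||y||r|^3\le\tfrac14r^{-8}y^2+\tfrac12r^{10}q^2,
\]
we obtain
\[
\dot q\ \ge\ r^{-10}\bigl(x_1^4+\tfrac14y^2r^2\bigr)+r^{10}\bigl(\tfrac12q^2-1\bigr).
\]
Evaluating at the extrema of $q$ gives $q^2\le2$. Hence the integral of $r^{-10}(x_1^4+\frac14y^2r^2)$ over any unit time interval is at most $4$.

Suppose that $|y|=r_0^2/2$ at a time when $|r|=r_0$. During the next unit of time, $r_0/2\le|r|\le2r_0$. Either $|y|\ge r_0^2/4$ throughout, or $\int|x_1|\ge r_0^2/4$. In both cases the integral is at least a fixed multiple of $r_0^{-2}$, which is a contradiction for small $r_0$. Thus $|y|<r^2/2$ on the whole loop.

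The inequality $|y|\le r^2/2$ therefore defines an open and closed subset of the small loops that do not rest at the origin. This subset contains the constant loops at all small nonzero equilibria, and none of its members meets $x=0$. A loop resting at the origin is not regular, so it belongs to no tether. Hence there is no $\varepsilon$-tether.

\end{document}
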